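\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\bK}{\mathbf K}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{On the weak interaction of two fast kinks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We describe for all times the collision of two fast kinks in a scalar field model with an even periodic potential, in general not integrable. If the Lorentz factor $\gamma$ is large, the kinks cross and separate forever, with an error $O(\gamma^{-3/2})$ in the energy norm. Under an explicit condition, which can fail only for trigonometric polynomials, the error has exactly this order and the collision is inelastic.
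\end{abstract}

\section{Introduction}

We consider, for a real valued $\phi$, the scalar field equation
\begin{equation}\label{eq}
\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
Our standing hypothesis is the following.
\begin{itemize}
\item[(H1)] $W\in C^\infty(\R)$ is even and $2\pi$-periodic, with $W(0)=0$, $W''(0)=1$ and $W>0$ in $(0,2\pi)$.
\end{itemize}
Since $W'$ is Lipschitz, solutions of finite energy are global. The energy density is $e=\frac12(\phi_t^2+\phi_x^2)+W(\phi)$. A basic example is the double sine-Gordon model
\begin{equation}\label{dsg}
W(a)=\frac{1}{1+\kappa}\Big(1-\cos a+\frac\kappa4(1-\cos 2a)\Big),\qquad \kappa>-1,
\end{equation}
which for $\kappa=0$ is the integrable sine-Gordon model.

The kink is the solution of $K'=\sqrt{2W(K)}$ with $K(0)=\pi$. It satisfies $K(-x)=2\pi-K(x)$ and $K'(x)\asymp e^{-|x|}$, and its energy is $M=\int K'^2$. For $|v|<1$ and $\gamma=(1-v^2)^{-1/2}$ we set
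\[
\bK_{v,y}=\big(K(\gamma(x-y)),\,-\gamma vK'(\gamma(x-y))\big),\qquad \cH=H^1(\R)\times L^2(\R).
\]
We fix $\iota=1$ (two kinks) or $\iota=-1$ (a kink and an antikink) and write $\vec\phi=(\phi,\phi_t)$. Solutions which are pure multi-kinks in one direction of time were constructed by Chen and Jendrej \cite{CJ}. We need the following version, proved in Sect.~\ref{s:ansatz}.

\begin{proposition}\label{p:in}
Assume (H1). If $v\in(0,1)$ and $\gamma$ is large enough, there is exactly one solution of \eqref{eq} such that
\[
\|\vec\phi(t)-\bK_{v,vt}-\iota\bK_{-v,-vt}\|_{\cH}=O(e^{\gamma t/4})\quad\text{as }t\to-\infty .
\]
\end{proposition}

The problem is to find what this solution does after the kinks meet. Our first result is that they pass through each other and never return.

\begin{theorem}\label{t:1}
Assume (H1). There are $\gamma_0$ and $C$, depending only on $W$, such that for $\gamma\ge\gamma_0$ the solution of Proposition \ref{p:in} satisfies
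\[
\sup_{t\in\R}\|\vec\phi(t)-\bK_{v,y(t)}-\iota\bK_{-v,-y(t)}\|_{\cH}\le C\gamma^{-3/2}
\]
for a function $y$ with $|y(t)-vt|\le C\gamma^{-4}\max(t,0)$.
\end{theorem}

For the lower bound we add one hypothesis.
\begin{itemize}
\item[(H2)] The function $\displaystyle F(a)=\int_\R\big[W'(a+K(r))-W'(a)\big]\,dr$ is not a constant multiple of $W'$.
\end{itemize}

\begin{theorem}\label{t:2}
Assume (H1)--(H2) and set $v'=\frac{1+4v}{4+v}\in(v,1)$. There are $\gamma_0$ and $c>0$, depending only on $W$, such that for $\gamma\ge\gamma_0$ the solution of Proposition \ref{p:in} satisfies
\begin{align}
&\liminf_{t\to+\infty}\int_{v't}^\infty e(t,x)\,dx\ge c\gamma^{-3},\label{low1}\\
&\liminf_{t\to+\infty}\ \inf_{v_1,v_2,y_1,y_2}\|\vec\phi(t)-\bK_{v_1,y_1}-\iota\bK_{v_2,y_2}\|_{\cH}\ge c\gamma^{-3/2}.\label{low2}
\end{align}
\end{theorem}

The total energy is $2\gamma M$. So a fraction of it of order exactly $\gamma^{-4}$ is radiated ahead of the kinks. Hypothesis (H2) fails for sine-Gordon, as it must. In Appendix \ref{s:app} we prove that it rarely fails otherwise.

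\begin{proposition}\label{p:H2}
Assume (H1). If $W$ is not a trigonometric polynomial, then (H2) holds. For the model \eqref{dsg}, (H2) holds for all $\kappa$ except $\kappa=0$ and one value $\kappa_*>0$.
\end{proposition}

Kink collisions in nonintegrable models have long been studied numerically, see \cite{CPS} for the double sine-Gordon model. The passage of fast kinks through each other was predicted in \cite{GHLY}. Amin, Lim and Yang \cite{ALY1,ALY2} computed formally the first correction, which corresponds to our function $g$ in \eqref{g}. Such an expansion says nothing about large times, nor about whether the emitted energy is later reabsorbed.

The closest rigorous result is due to Moutinho \cite{Mo}, who describes the almost elastic collision of two slow kinks in the $\phi^6$ model. Kink--antikink pairs at the threshold energy are classified in \cite{JKL}. We know of no earlier theorem on fast kinks, and of no earlier proof that a kink collision with nonzero asymptotic speeds is inelastic. For other equations, inelasticity was proved by Martel and Merle \cite{MM1,MM2} and Mu\~noz \cite{Mu}, see also Perelman \cite{P}. The fast collisions for the nonlinear Schr\"odinger equation in \cite{HMZ,AFS} are followed for times logarithmic in the speed.

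Our starting point is the notion of weak interaction of Cuccagna and Maeda \cite{CM1,CM2}. They follow for all times a Schr\"odinger ground state which meets a potential. The two objects may overlap completely, provided the time integral of the overlap is small, as it is at high speed. Both objects are then kept in the ansatz, and each is controlled in its own frame. Here speeds are less than $1$, but the Lorentz contraction has the same effect: the spacetime integral of the overlap is $O(\gamma^{-2})$.

For large times \cite{CM1,CM2} use Strichartz estimates in dimension 3. We have no such estimates, and our kinks may have internal modes and threshold resonances. We combine instead the Bogomol'nyi identity \cite{B} with an almost monotonicity of the momentum on one side of a timelike line, in the spirit of Martel, Merle and Tsai \cite{MMT}. The nonlinear part of the momentum flux has no sign and need not be integrable in time. Lemma \ref{l:conv} overcomes this by a sup-convolution, a device from the theory of viscosity solutions \cite{CIL}, which evaluates the flux only where the energy density is low. The same lemma shows that radiation emitted ahead of a kink stays there. Detecting inelasticity by such outgoing energy is an idea of \cite{MM2}.

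We do not claim that the remainder in Theorem \ref{t:1} disperses. We also leave open whether the collision is inelastic for the trigonometric polynomials, other than sine-Gordon, which violate (H2).

We use the following notation. We set
\[
\eps=\frac{1-v}{1+v}=\frac1{\gamma^2(1+v)^2}\asymp\gamma^{-2},\qquad R=(\log\eps)^2 ,
\]
and always take $\eps$ small in terms of $W$. Constants $c,C>0$ depend only on $W$. The symbol $O(\eps^\infty)$ means $O(\eps^n)$ for every $n$. For example, $e^{-cR^{3/4}}=O(\eps^\infty)$.

\section{The Ansatz}\label{s:ansatz}

We introduce the null coordinates $X=\frac{t+x}{2\sqrt\eps}$, $Y=\frac{t-x}{2\sqrt\eps}$, in which \eqref{eq} reads $\phi_{XY}+\eps W'(\phi)=0$. We also set
\[
s=\gamma(t-vx)=\eps X+Y,\quad z=\gamma(x-vt)=\eps X-Y,\quad \bar z=\gamma(x+vt)=X-\eps Y .
\]
Thus $(s,z)$ is the rest frame of the kink moving to the right. We look for
\[
\phi=A+B+\psi,\qquad A=\iota K(\bar z),\quad B=K(z).
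\]
With $\cI u(X,Y)=\int_{-\infty}^X\int_{-\infty}^Yu$, we solve
\begin{equation}\label{volt}
\psi=-\eps\,\cI\,[S+N(\psi)],
\end{equation}
where
\[
S=W'(A+B)-W'(A)-W'(B),\qquad N(\psi)=W'(A+B+\psi)-W'(A+B).
\]
Since $W'$ is periodic and $W'(0)=0$, the function $S$ and its derivatives in $z,\bar z$ are $O(e^{-|z|-|\bar z|})$. In particular
\begin{equation}\label{S}
|S|\le Ce^{-\frac34(|X|+|Y|)} .
\end{equation}
So $\iint|S|\,dt\,dx=O(\eps)$: this is the weakness of the interaction.

Let $\chi(r)=\min(1,e^{r/2})$ and $|u|_1=|u|+|u_X|+|u_Y|$.

\begin{lemma}\label{l:psi}
Equation \eqref{volt} has a $C^2$ solution such that
\begin{align}
|\psi|_1&\le C\eps\, e^{aX+bY}&&\text{for all } a,b\in[\tfrac18,\tfrac12],\label{psi1}\\
|\psi+\eps\,\cI S|_1&\le C\eps^2R^2\chi(X)\chi(Y)&&\text{for }X,Y\le4R .\label{psi2}
\end{align}
Furthermore $|\cI S|_1\le C\chi(X)\chi(Y)$ and $|\cI S|_1\le C(e^{-|X|/2}+e^{-|Y|/2})$.
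\end{lemma}
\begin{proof}
The operator $\cI$ has norm $1/(ab)$ on $e^{aX+bY}L^\infty$, and $N$ is Lipschitz with $N(0)=0$. So the Picard iterates converge in all these spaces. Differentiating \eqref{volt} gives \eqref{psi1} and the regularity.

The first bound on $\cI S$ follows from \eqref{S}. The second also uses $\iint S\,dXdY=0$, which holds because $S$ is odd under $(X,Y)\to(-X,-Y)$.

For $r\le4R$ we have $\int_{-\infty}^r\chi\le(2+4R)\chi(r)$. Since $\eps R^2$ is small, \eqref{volt} gives $|\psi|\le C\eps\chi(X)\chi(Y)$ for $X,Y\le4R$. Inserting this in $\psi+\eps\cI S=-\eps\cI N(\psi)$ gives \eqref{psi2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:in}]
By \eqref{psi1}, $|\psi|_1\le C e^{\frac38(X+Y)-\frac18|X-Y|}$. Since $X+Y=t/\sqrt\eps$ and $\eps^{-1/2}\ge\gamma$, this gives existence. The difference of two solutions grows in $\cH$ at most like $e^{Ct}$, which gives uniqueness for $\gamma>4C$.
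\end{proof}

By uniqueness, $\phi(t,x)=2\pi(1+\iota)-\iota\phi(t,-x)$. Hence $e$ is even in $x$. Letting $t\to-\infty$ in the conservation of energy, we get
\begin{equation}\label{half}
\int_0^\infty e(t,x)\,dx=\gamma M\quad\text{for all }t.
\end{equation}

From now on we work with $\varphi=\phi-2\pi\iota$, which also solves \eqref{eq}. The function $F$ of (H2) is smooth, odd and $2\pi$-periodic. So $F(K(z))$ is odd in $z$, and
\begin{equation}\label{g}
g(z)=-\int_z^\infty F(K(r))\,dr
\end{equation}
is $O(e^{-|z|})$ together with its derivatives. Let $P_0$ be the point $X=Y=R$, and let $\Gamma$ be the null ray $\{X=R,\ Y\le R\}$, parametrized by $z=\eps R-Y$.

\begin{lemma}\label{l:ray}
We have $\|\varphi-K-\eps g\|_{H^1(\Gamma)}\le C\eps^2R^3$. On the part of $\Gamma$ where $Y\le0$,
\begin{equation}\label{tail}
|\varphi-2\pi|+|\varphi_Y|\le C(e^{Y/2}+e^{-R+\eps Y}).
\end{equation}
\end{lemma}
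\begin{proof}
We have $\varphi-K(z)=\psi+(A-2\pi\iota)$. On $\Gamma$ the last term and its $Y$ derivative are $O(e^{-R+\eps Y})$, so its $H^1$ norm is $O(\eps^\infty)$. With Lemma \ref{l:psi} this gives \eqref{tail}.

Replacing $(z,\bar z)$ by $(-Y,X)$ changes $S$ by $O(\eps e^{-(|X|+|Y|)/2})$. Since $\int W'(K)=0$ and $-K(X)=K(-X)-2\pi$, for both values of $\iota$ we obtain
\[
\int_{-\infty}^RS\,dX=F(K(-Y))+O(\eps e^{-|Y|/2}).
\]
Hence $-\cI S(R,Y)-g(-Y)$ and its derivative are $O(\eps\chi(Y))$. Finally $g(-Y)-g(z)$ is $O(\eps R)$ in $H^1$, and we conclude by \eqref{psi2}.
\end{proof}

\section{Equations}

\subsection{Energy and momentum to the right of a point}

We set $w(X,Y)=\int_{-\infty}^Y(Y-Y')\varphi_Y^2(X,Y')\,dY'$. The integral converges exponentially, and the equation gives
\begin{equation}\label{null}
w_{YY}=\varphi_Y^2,\qquad w_{XY}=-2\eps W(\varphi),\qquad w_{XX}=\varphi_X^2 .
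\end{equation}
In the frame $(s,z)$ these identities become
\begin{equation}\label{hess}
w_{zz}=\tfrac12(\varphi_s^2+\varphi_z^2)+W,\qquad w_{sz}=\varphi_s\varphi_z,\qquad w_{ss}=\tfrac12(\varphi_s^2+\varphi_z^2)-W ,
\end{equation}
and they have the same form in the frame $(t,x)$. We set
\[
\cE=-w_z,\qquad\cP=w_s,\qquad\text{so that}\qquad \cE+\cP=w_Y,\quad\cE-\cP=-w_X/\eps .
\]

We write $P\preceq P'$ if $X\le X'$ and $Y\ge Y'$, that is, if $P'$ lies to the right of $P$ in a spacelike or null direction. The functions $w$ and $\cE\pm\cP$ tend to $0$ as $Y\to-\infty$ with $X$ fixed. By \eqref{null},
\begin{equation}\label{mono}
w\text{ and }\cE\pm\cP\text{ are nonnegative and nonincreasing for }\preceq .
\end{equation}
So they also tend to $0$ at the right end of every spacelike line. Thus $\cE$ is the energy to the right of a point in the frame $(s,z)$, and
\begin{equation}\label{lab}
\int_x^\infty e\,dx'=-w_x=\gamma(\cE+v\cP).
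\end{equation}
By \eqref{tail} and \eqref{mono},
\begin{equation}\label{far}
w+\cE=O(\eps^\infty)\quad\text{in }\{X\ge R,\ Y\le-R^{3/4}\}.
\end{equation}

From now on the arguments of functions are $(s,z)$, unless otherwise stated. We set
\[
f=-w-Mz,\qquad h(s)=f(s,-s/2).
\]
The function $f$ is concave in $z$. By \eqref{half} and \eqref{lab},
\begin{equation}\label{f}
f_z=\cE-M,\qquad f_x=\gamma(f_z-vf_s)=-\int_0^xe\,dx' .
\end{equation}
Since $f_s=-\cP$, \eqref{mono} gives
\begin{equation}\label{fs}
f_s(P')\le f_s(P)+\cE(P)-\cE(P')\quad\text{if }P\preceq P' .
\end{equation}

\subsection{The distance from a kink}

Let $\Sigma=\sqrt{2W}$ in $[0,2\pi]$ and $\Sigma=-\sqrt{2W}$ elsewhere. This function is Lipschitz in $\R$ and smooth in $(-2\pi,4\pi)$. Let $G(a)=\int_0^a\Sigma$. For $|a|\le1$ we have $G(a)\asymp a^2$ and $M-G(2\pi+a)\asymp a^2$. We set
\[
\cB=\cE-M+G(\varphi).
\]
By a \emph{curve} we mean the graph of a piecewise linear function $s(z)$ with $|s'|\le1$. If $u(z)=\varphi(s(z),z)$, then \eqref{hess} gives along the curve
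\begin{equation}\label{bog}
-2\frac{d\cB}{dz}=(u'-\Sigma(u))^2+(1-s'^2)\varphi_s^2 .
\end{equation}
Also $\cB\to0$ as $Y\to-\infty$ with $X$ fixed. So $\cB$ is nonnegative and nonincreasing for $\preceq$. On a curve with left endpoint $P$, the integral of the right side of \eqref{bog} is at most $2\cB(P)$. Using \eqref{bog} on $\Gamma$ and Lemma \ref{l:ray}, we get
\begin{equation}\label{B0}
\cB(P_0)\le C\eps^2 .
\end{equation}

\begin{lemma}\label{l:ode}
Let $I$ be an interval, $z_0\in I$ and $|z_0-\xi|\le3$. Suppose that
\[
\|u'-\Sigma(u)\|_{L^2(I)}+|u(z_0)-K(z_0-\xi)|\le\delta
\]
with $\delta$ small. Then $u-K(\cdot-\xi)$ has norm at most $C\delta$ in $H^1(I)\cap L^\infty(I)$.
\end{lemma}
\begin{proof}
Take $\xi=0$, $r=u-K$ and $b=u'-\Sigma(u)$. While $|r|\le1$ we have $r'=(K''/K')r+b+O(r^2)$. For $z'$ between $z_0$ and $z$ we have $K'(z)/K'(z')\le Ce^{-|z-z'|}$. So variation of constants gives
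\[
\|r\|_{L^2}+\|r\|_{L^\infty}\le C\big(\delta+\|r\|_{L^\infty}\|r\|_{L^2}\big)
\]
on bounded subintervals containing $z_0$. We conclude by continuity in the subinterval, and then use the equation to bound $r'$.
\end{proof}

\section{Bootstrapping}

Theorem \ref{t:1} is a consequence of the following bounds.

\begin{theorem}\label{t:b}
With $\Theta=C\eps^2$ we have
\begin{align}
\cB(s,-5s/8)&\le\Theta&&\text{for }s\ge R,\label{b1}\\
h(s)-h(s')&\le\Theta\,(s-s')&&\text{for }R/2\le s'\le2s/3 .\label{b2}
\end{align}
\end{theorem}

For $s_*\ge R$ we define $\delta=\delta(s_*)>0$ by
\[
\delta^2=\eps^2+\cB(P_0)+\max_{R\le s\le s_*}\cB(s,-5s/8).
\]

\begin{proposition}\label{p:b}
There are $\delta_0>0$ and $C$ such that, if $\delta(s_*)\le\delta_0$, then \eqref{b1}--\eqref{b2} hold for $s\le s_*$ with $\Theta=C(\eps^2+R^{-1/5}\delta^2)$.
\end{proposition}

\subsection{Proof that Proposition \ref{p:b} implies Theorem \ref{t:b}}

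The function $\delta(s_*)$ is continuous. Since $P_0\preceq(R,-5R/8)$, \eqref{B0} gives $\delta(R)\le C\eps$. As long as $\delta\le\delta_0$, the proposition gives $\delta^2\le C\eps^2+CR^{-1/5}\delta^2$, hence $\delta\le C\eps<\delta_0$. So $\delta(s_*)\le C\eps$ for all $s_*$. \qed

\subsection{The position of the kink}

Let $I_s=[2\eps R-s,\infty)$ for $s\le R$, and $I_s=[-5s/8,\infty)$ for $s>R$. For $s\le R$ the left endpoint of $\{s\}\times I_s$ is on $\Gamma$. So $\cB\le\delta^2$ on $\{s\}\times I_s$ for all $s\le s_*$.

\begin{lemma}\label{l:track}
Let $\delta=\delta(s_*)$ be small. There is a function $\xi(s)$, vanishing for $s\le1$ and with Lipschitz constant $C\delta$, such that for $s\le s_*$
\begin{equation}\label{tr}
\|\varphi(s)-K(\cdot-\xi(s))\|_{H^1(I_s)}+\|\varphi_s(s)\|_{L^2(I_s)}\le C\delta .
\end{equation}
For $R^{3/4}\le s\le s_*$ we have
\begin{align}
\varphi^2+|\cE-M|+\int_{-5s/8}^{-s/8}\varphi^2dz'&\le C\delta^2&&\text{if }-5s/8\le z\le-s/8,\label{left}\\
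(\varphi-2\pi)^2+\cE&\le C\delta^2&&\text{if }z\ge s/8.\label{right}
\end{align}
\end{lemma}
\begin{proof}
The bound on $\varphi_s$ follows from \eqref{bog}. For $s\le2$, consider the curve which starts at the point of $\Gamma$ at time $2$, follows $\Gamma$ down to time $s$, and then follows $\{s\}\times I_s$. Lemmas \ref{l:ray} and \ref{l:ode} give \eqref{tr} with $\xi=0$. In particular $\varphi(2,\xi_2)=\pi$ for some $|\xi_2|\le C\delta$.

Suppose that $n\ge2$ and $\varphi(n,\xi_n)=\pi$ with $|\xi_n|\le C\delta n$. Let $n\le s\le\min(n+1,s_*)$. Lemma \ref{l:ode} on the segment from $(n,\xi_n)$ to $(s,\xi_n+1)$ gives $|\varphi(s,\xi_n+1)-K(1)|\le C\delta$. A second application, on $\{s\}\times I_s$, gives \eqref{tr} with $\xi_n$ in place of $\xi(s)$. If $n+1\le s_*$, there is therefore $\xi_{n+1}$ with $\varphi(n+1,\xi_{n+1})=\pi$ and $|\xi_{n+1}-\xi_n|\le C\delta$. The constants do not depend on $n$, since each step starts from the exact value $\pi$. We let $\xi$ be the linear interpolation of $\xi_1=0,\xi_2,\dots$, constant after the last node.

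In the regions in \eqref{left}--\eqref{right} we have $|z-\xi(s)|\ge R^{3/4}/10$, so the tail of the kink is $O(\eps^\infty)$. These bounds then follow from \eqref{tr} and $\cE-M=\cB-G(\varphi)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:1}}

Let first $t\le2\sqrt\eps R$, that is $X+Y\le2R$, and take $y(t)=vt$. On the line of time $t$,
\[
\|(\psi,\psi_t)\|_\cH^2\le C\eps^{-1/2}\int|\psi|_1^2\,dX .
\]
By Lemma \ref{l:psi}, the part $X,Y\le4R$ contributes $O(\eps^2)$ to the integral. If $X\ge4R$ then $Y\le-X/2$, and \eqref{psi1} gives $|\psi|_1\le C\eps e^{-X/8}$. The part $Y\ge4R$ is symmetric. So the squared norm is $O(\eps^{3/2})=O(\gamma^{-3})$.

Let now $t>2\sqrt\eps R$. By Theorem \ref{t:b}, Lemma \ref{l:track} holds for all $s$ with $\delta=C\eps$. By symmetry it is enough to estimate the error for $x\ge0$. The line of time $t$ is $s=t/\gamma-vz$. It meets $z=-s/4$ at some $s=s_1$. We choose a point $P_1$ on it as follows.
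\begin{itemize}
\item If $s_1\ge R$, then $P_1=(s_1,-s_1/4)$.
\item If $s_1<R$, then $P_1$ is the point with $Y=R$. In this case $P_0\preceq P_1$ and $z(P_1)\le-3R/8$.
\end{itemize}
In both cases $x(P_1)\ge0$ and $\cB(P_1)\le C\eps^2$.

The line meets the graph of $\xi$ at a point $(s_0,\xi_0)$ with $\xi_0\in I_{s_0}$ and $|\xi_0|\le C\eps t/\gamma$. There $|\varphi-\pi|\le C\eps$, and $z(P_1)-\xi_0\le-R/5$. Set $y(t)=vt+\xi_0/\gamma$, so that $|y(t)-vt|\le C\gamma^{-4}t$. By \eqref{bog} and Lemma \ref{l:ode}, on the part of the line to the right of $P_1$ we have
\[
\|\varphi-K(\cdot-\xi_0)\|_{H^1(dz)}\le C\eps,\qquad\int\varphi_s^2\,dz\le C\gamma^2\eps^2 .
\]
Here $dz=\gamma\,dx$ and $\varphi_s=\gamma(\varphi_t+v\varphi_x)$. Hence $\vec\varphi-\bK_{v,y(t)}$ has norm at most $C\gamma^{1/2}\eps$ in $H^1\times L^2$ of $\{x\ge x(P_1)\}$. Also $|\varphi(P_1)|\le C\eps$, and so $|\cE(P_1)-M|\le C\eps^2$.

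We claim that $f_s(P_1)\le C\eps^2$. At $P_0$ we have $x=0$, so \eqref{f} and \eqref{B0} give
\begin{equation}\label{fs0}
vf_s(P_0)=\cE(P_0)-M\le C\eps^2 .
\end{equation}
If $s_1<R$, the claim follows from \eqref{fs}. If $s_1\ge R$, by \eqref{b2} there is $s_2\in[5s_1/6,3s_1/2]$ with $h'(s_2)\le C\eps^2$. The point $P_2=(s_2,-s_2/2)$ satisfies $P_2\preceq P_1$. Since $h'=f_s-f_z/2$, the claim follows from \eqref{left} and \eqref{fs}.

By the claim and \eqref{f}, $\int_0^{x(P_1)}e\,dx\le C\gamma\eps^2$. This is small, and $|\partial_xG(\varphi)|\le e$. So $|\varphi|\le1$ on $[0,x(P_1)]$, and there the $H^1\times L^2$ norm of $\vec\varphi$ is at most $C\gamma^{1/2}\eps$. The tail of $\bK_{v,y(t)}$ on this interval and the tail of the other kink on $x\ge0$ are $O(\eps^\infty)$. Since $\gamma^{1/2}\eps\asymp\gamma^{-3/2}$, the theorem is proved. \qed

\section{Proof of Proposition \ref{p:b}}

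For $\sigma=\pm1/2$ we set
\[
H_\sigma(s)=w(s,\sigma s),\qquad H_\sigma[a,b]=\frac{H_\sigma(b)-H_\sigma(a)}{b-a}.
\]
The next lemma says that $H_\sigma$ is almost convex when there is no kink near the line $z=\sigma s$.

\begin{lemma}\label{l:conv}
There are $\tau_0$ and $C$ with the following property. Let $\tau\ge\tau_0$, $0<\Delta\le1$, $m\in\R$ and $\varphi_*\in\{0,2\pi\}$. Suppose that
\[
|\cE-m|\le\Delta\quad\text{and}\quad(\varphi-\varphi_*)^2\le\Delta\qquad\text{for }\tau\le s\le s_*,\ |z-\sigma s|\le s/8 .
\]
Then for $2\tau\le a\le2b/3$ and $b\le s_*$ we have
\[
H_\sigma[a,b]\ge H_\sigma[\tau,2\tau]-C\Delta\tau^{-1/5}.
\]
\end{lemma}
\begin{proof}
Let $u=\varphi-\varphi_*$, $D=\partial_s+\sigma\partial_z$ and $\beta=(1-\sigma^2)/4$. By \eqref{hess} and the equation,
\begin{align*}
D^2w&=(u_z+\sigma u_s)^2+2\beta\,(u_s^2-u_z^2-2W(u))\\
&=(u_z+\sigma u_s)^2+\beta(\partial_s^2-\partial_z^2)u^2+2\beta\,(uW'(u)-2W(u)).
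\end{align*}
We have $\partial_s^2-\partial_z^2=D^2-\partial_z(2\sigma D+4\beta\partial_z)$. Since $W$ is even, $uW'(u)-2W(u)=O(u^4)$. Therefore, in the region of the hypothesis,
\begin{equation}\label{flux}
D^2(w-\beta u^2)\ge\partial_zq-Cu^4,\qquad|q|\le C|u|(|u_s|+|u_z|)\le Cw_{zz}.
\end{equation}

Fix $T\in[\tau,s_*)$ and set $\ell=T^{2/5}$. Let $\rho\ge0$ be smooth, even, supported in $[-1,1]$ and of integral $1$. For $T\le s\le\min(12T,s_*)$ and $|r|\le5\ell^2$ define
\[
\Phi(s,r)=\int\rho(r')\,(w-\beta u^2)(s,\sigma s+r+\ell r')\,dr'+mr-\Delta r^2/\ell^2 .
\]
If $\tau_0$ is large, this only involves the region of the hypothesis. Since $w_z=-\cE$,
\[
|\Phi(s,r)+\Delta r^2/\ell^2-H_\sigma(s)|\le\Delta(|r|+\ell+1).
\]
So any maximum point $r$ of $\Phi(s,\cdot)$ satisfies $|r|\le2\ell^2$. Moreover $\Psi(s)=\max_r\Phi(s,r)$ satisfies $|\Psi-H_\sigma|\le C\Delta\ell^2$.

At a maximum point we have $\Phi(s,r+3\ell)+\Phi(s,r-3\ell)-2\Phi(s,r)\le0$. The terms $u^2$ and $r^2$ contribute $O(\Delta)$ to this second difference. Since $w_{zz}\ge0$, the term $w$ contributes at least $\ell E$, where
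\[
E=\int_{|z-\sigma s-r|\le\ell}w_{zz}\,dz .
\]
Thus $E\le C\Delta/\ell$. By Sobolev's inequality, $\int u^4\,dz\le CE^2$ over the same interval. So at a maximum point \eqref{flux} gives
\[
\partial_s^2\Phi(s,r)\ge-C\ell^{-2}E-C\ell^{-1}E^2\ge-C\Delta\ell^{-3}.
\]
It follows that the continuous function $\Psi(s)+C\Delta\ell^{-3}s^2$ is touched from below, at every interior point, by a $C^2$ function with positive second derivative. Hence it is convex. Both $\ell^2$ and $\ell^{-3}T^2$ equal $T^{4/5}$. We conclude that on $[T,\min(12T,s_*)]$ the function $H_\sigma$ is within $C\Delta T^{4/5}$ of a convex function.

Consequently, if $2T\le a<4T$, $3a/2\le b\le3a$ and $b\le s_*$, then
\[
H_\sigma[a,b]\ge H_\sigma[T,2T]-C\Delta T^{-1/5}.
\]
We apply this with $T=2^j\tau$ and sum the geometric series of the errors. This proves the lemma when $b\le3a$. A longer interval is a union of adjacent intervals of this kind.
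\end{proof}

We now prove the proposition. Let $R/4\le s\le R/2$ and $P=(s,-s/2)$, so that $P_0\preceq P$. Lemma \ref{l:track} with $s_*=R$, where $\delta\le C\eps$, gives $|\cE(P)-M|\le C\eps^2$. By \eqref{fs} and \eqref{fs0}, which do not depend on Theorem \ref{t:b}, we get $h'(s)\le C\eps^2$.

By \eqref{left} we can apply Lemma \ref{l:conv} with $\sigma=-1/2$, $\tau=R/4$, $m=M$, $\varphi_*=0$ and $\Delta=C\delta^2$. Since $h(s)=Ms/2-H_{-1/2}(s)$, this gives \eqref{b2} with $\Theta=C(\eps^2+R^{-1/5}\delta^2)$.

For \eqref{b1}, fix $s\in[R,s_*]$ and set $z_1=-5s/8$. By \eqref{left} there is $z_2\in[-s/2,-s/4]$ with $G(\varphi(s,z_2))\le C\delta^2/s$. We have $|\partial_zG(\varphi)|\le w_{zz}$ and $\cB(s,z_2)\ge0$. So, omitting $s$,
\[
G(\varphi(z_1))\le G(\varphi(z_2))+\cE(z_1)-\cE(z_2)\le2G(\varphi(z_2))+\cE(z_1)-M .
\]
By this and the concavity of $f$ in $z$,
\begin{equation}\label{close}
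\cB(s,z_1)\le2f_z(s,z_1)+\frac{C\delta^2}s\le\frac{16}s\big[f(s,z_1)-f(s,-3s/4)\big]+\frac{C\delta^2}s .
\end{equation}
Since $f_z=\cB-G(\varphi)\ge-G(\varphi)$, \eqref{left} gives $f(s,z_1)\le h(s)+C\delta^2$.

Next let $s'=\frac{4-3v}{4-2v}\,s\in[s/2,2s/3]$. The points $(s,-3s/4)$ and $(s',-s'/2)$ have the same time $t$. Both lie in $x>0$, and the second is further to the right. By \eqref{f}, $f_x\le0$ for $x\ge0$, so $f(s,-3s/4)\ge h(s')$. Inserting these two bounds in \eqref{close} and using \eqref{b2}, we obtain \eqref{b1}. \qed

\section{Linear dispersion}

Let $L=-\partial_z^2+W''(K)$ and $\omega=\sqrt{1+k^2}$. The potential $W''(K)-1$ decays exponentially. We use the following standard facts about such operators, see \cite{DT}.
\begin{itemize}
\item[(a)] $L$ has finitely many eigenvalues $0=\omega_0^2<\dots<\omega_n^2<1$, all simple. The eigenfunctions are $\theta_0=K',\theta_1,\dots,\theta_n$, with $\theta_j\sim c_j\exp(-z\sqrt{1-\omega_j^2})$ as $z\to+\infty$ and $c_j\ne0$.
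\item[(b)] The solution $J(z,k)$ of $LJ=\omega^2J$ with $J\sim e^{ikz}$ as $z\to-\infty$ is holomorphic in $k$ near $\R$. It is $O((1+|z|)e^{|\mathrm{Im}\,k||z|})$, locally uniformly in $k$.
\item[(c)] For $k$ in a compact subset of $\R\setminus\{0\}$ we have $J=e^{ikz}m_0$ for $z\le0$, and $J=e^{ikz}m_1+e^{-ikz}m_2$ for $z\ge0$. Here $m_j(z,k)$ and $\partial_zm_j$ are bounded with all their $k$ derivatives.
\item[(d)] The functions $J(\cdot,k)$, $k\in\R\setminus\{0\}$, give an eigenfunction expansion of the orthogonal complement of the $\theta_j$.
\end{itemize}
For $\alpha\in C_c^\infty(\R\setminus\{0\})$, the wave packet
\begin{equation}\label{wp}
\zeta(s,z)=\int\alpha(k)J(z,k)e^{-i\omega s}\,dk
\end{equation}
solves $\zeta_{ss}+L\zeta=0$. Writing $\zeta^\flat(z)=\zeta(-z,z)$, we have
\[
\int g'\zeta^\flat\,dz=\int\alpha\Lambda\,dk,\qquad\Lambda(k)=\int g'(z)J(z,k)e^{i\omega z}\,dz .
\]
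By (b), $\Lambda$ is real analytic on $\R$. We will also use the form
\[
\Omega(\eta,\zeta)=(\eta_s\zeta-\eta\zeta_s)\,dz+(\eta_z\zeta-\eta\zeta_z)\,ds .
\]
If $\zeta_{ss}+L\zeta=0$, then $d\Omega=\zeta\,(\eta_{ss}+L\eta)\,ds\wedge dz$. On a line $ds=\pm dz$ we have $\Omega=\pm(\zeta\,d\eta-\eta\,d\zeta)$.

\begin{lemma}\label{l:nz}
If (H2) holds, then $\Lambda\not\equiv0$.
\end{lemma}
\begin{proof}
Suppose $\Lambda\equiv0$ and let $\tilde g\in C_c^\infty(\R)$ be real. We first construct a solution of $\eta_{ss}+L\eta=0$ with $\eta^\flat=\tilde g$. Set $\mu=(s+z)/2$ and $\nu=(s-z)/2$. In the two quadrants $\{\pm\mu\ge0,\ \pm\nu\le0\}$ solve the Volterra equations
\[
\eta(\mu,\nu)=\tilde g(-\nu)-\int_0^\mu\int_{\mp\infty}^\nu W''(K)\,\eta .
\]
The solutions vanish for large $|\nu|$ and agree at the origin. So on $s=0$ they define compactly supported data in $H^1\times L^2$. By finite speed of propagation, the solution with these data coincides with $\eta$ in both quadrants.

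Let $\zeta_1,\dots,\zeta_{2n+2}$ be the solutions $K'$, $sK'$, $\theta_j\cos\omega_js$ and $\theta_j\sin\omega_js$, for $1\le j\le n$. Stokes' formula between the lines $s=0$ and $s=-z$ gives
\[
\int_{s=0}\Omega(\eta,\zeta_i)=2\int\tilde g\,(\zeta_i^\flat)'\,dz .
\]
If all these numbers vanish, the data of $\eta$ are orthogonal to all the $\theta_j$. By (d), $\eta$ is then a limit of real parts of wave packets in the energy norm, hence uniformly in $\R^2$. Since $\Lambda\equiv0$, we get $\int g'\tilde g=0$.

Therefore $g'$ is a linear combination of the $(\zeta_i^\flat)'$, and $g$ is the same combination of the $\zeta_i^\flat$. Now $g=O(e^{-z})$ as $z\to+\infty$. By (a), the terms containing $\theta_n,\dots,\theta_1$ must vanish, one after the other, and then so must the term $zK'$. Thus $g=\lambda K'$ for a constant $\lambda$. Differentiating, $F(K)=\lambda W'(K)$, which contradicts (H2).
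\end{proof}

\begin{lemma}\label{l:packet}
If (H2) holds, there is a solution of $\zeta_{ss}+L\zeta=0$ with the following properties. We have $\int g'\zeta^\flat\ne0$, the function $\zeta$ and its first derivatives are bounded, and for $s\ge1$
\[
\|(\zeta,\zeta_s)(s)\|_{L^2(\R)}\le C,\qquad\|(\zeta,\zeta_s)(s)\|_{L^2(z\le3s/4)}\le Cs^{-2}.
\]
\end{lemma}
\begin{proof}
By Lemma \ref{l:nz} and analyticity, there is $\alpha\in C_c^\infty(2,\infty)$ with $\int\alpha\Lambda\ne0$. Define $\zeta$ by \eqref{wp}. The pointwise bounds follow from (c). The first $L^2$ bound follows from $\zeta(s)=e^{-is\sqrt L}\zeta(0)$. On the support of $\alpha$ we have $d\omega/dk\ge2/\sqrt5>3/4$. So for $z\le3s/4$ the phases given by (c) have $k$ derivative at least $c(s+|z|)$ in modulus. Integration by parts gives the last bound.
\end{proof}

\section{Proof of Theorem \ref{t:2}}

We use Lemma \ref{l:track} with $\delta=C\eps$. We first find radiation ahead of the kink at time $s=R$.

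\begin{lemma}\label{l:emit}
We have $\cE(R,3R/4)\ge c\eps^2$.
\end{lemma}
\begin{proof}
Let $\eta=\varphi-K(z)$ and let $\zeta$ be given by Lemma \ref{l:packet}. We apply Stokes' formula to $\Omega(\eta,\zeta)$ in the triangle $\{X\ge R,\ Y\ge-R,\ s\le R\}$, whose sides have length $O(R)$.

By \eqref{tr}, $|\eta|\le C\eps R$ in the triangle. Since $\eta_{ss}+L\eta=O(\eta^2)$, the area integral is $O(\eps^2R^4)$.

On the side $Y=-R$, \eqref{hess} gives $-d\cE/dz=\frac12(d\varphi/dz)^2+W(\varphi)$, and $\varphi$ is close to $2\pi$. By \eqref{far}, the $H^1$ norm of $\eta$ on this side is $O(\eps^\infty)$, and so is its contribution.

The side $X=R$ lies on $\Gamma$, where $s=2\eps R-z$. By Lemma \ref{l:ray} and an integration by parts, it contributes $\pm2\eps\int g'\zeta^\flat+o(\eps)$. Therefore, on the side $s=R$,
\[
\Big|\int_{2\eps R-R}^{3R}(\eta_s\zeta-\eta\zeta_s)\,dz\Big|\ge c\eps .
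\]
On this side $\|(\eta,\eta_s)\|_{L^2}\le C\eps R$ by \eqref{tr}. By Lemma \ref{l:packet}, the part $z\le3R/4$ of the integral is $O(\eps/R)$. Hence $\|(\eta,\eta_s)\|_{L^2(3R/4,3R)}\ge c\eps$. On this interval $\eta=\varphi-2\pi+O(\eps^\infty)$ and $W(\varphi)\ge c(\varphi-2\pi)^2$. The lemma follows.
\end{proof}

We now show that this radiation is never lost. Write $H=H_{1/2}$. Since $w(s,z)=\int_z^\infty\cE$, Lemma \ref{l:emit} gives $H(R)\ge c_0\eps^2R$ for a fixed $c_0>0$. For $R^{3/4}\le\tau\le R$, \eqref{far} and \eqref{right} give
\[
H(\tau)=w(\tau,\tau+2R^{3/4})+\int_{\tau/2}^{\tau+2R^{3/4}}\cE(\tau,z)\,dz\le C\eps^2\tau .
\]
So there is a fixed integer $j$ with $H[2^{-j}R,R]\ge c_0\eps^2/2$. Hence $H[\tau,2\tau]\ge c_0\eps^2/2$ for some $\tau\in[2^{-j}R,R/2]$.

By \eqref{right}, Lemma \ref{l:conv} applies with $\sigma=1/2$, $m=0$, $\varphi_*=2\pi$, $\Delta=C\eps^2$ and any $s_*$. For small $\eps$ it gives
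\[
H[5s/6,3s/2]\ge c_0\eps^2/4\quad\text{for all }s\ge2R .
\]
We have $H'=\cP-\cE/2$. So for each $s\ge 2R$ there is $s_2\in[5s/6,3s/2]$ such that $\cP\ge c_0\eps^2/4$ at the point $P=(s_2,s_2/2)$. Notice that $(s,s/4)\preceq P$. By \eqref{mono} and $\cE\ge|\cP|$,
\[
(\cE+v\cP)(s,s/4)\ge(\cE+v\cP)(P)\ge c_0\eps^2/4 .
\]
The line $z=s/4$ is the line $x=v't$. So \eqref{lab} gives \eqref{low1}.

For \eqref{low2}, it is enough to consider states $\bK_{v_1,y_1}+\iota\bK_{v_2,y_2}$ within distance $\gamma^{-3/2}$ of $\vec\phi(t)$, with $t$ large. By Theorem \ref{t:1}, the first component of such a state varies by almost $2\pi$ on each of the intervals $[\pm y(t)-1,\pm y(t)+1]$. A boosted kink has width at most that of $K$. So one of $y_1,y_2$ is within a fixed distance of $y(t)$, and the other is within a fixed distance of $-y(t)$.

Since $v'-v\ge\gamma^{-2}/5$, we have $v't-y(t)\to+\infty$. Therefore on $x\ge v't$ the state tends to the vacuum $(2\pi(1+\iota),0)$ in $H^1\times L^2$, uniformly in $v_1,v_2$. Finally,
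\[
e\le C\big(\phi_t^2+\phi_x^2+(\phi-2\pi(1+\iota))^2\big),
\]
so \eqref{low2} follows from \eqref{low1}. \qed

\appendix
\section{Proof of Proposition \ref{p:H2}}\label{s:app}

Write $W(a)=\sum_{n\ge0}W_n\cos na$. The function $\sin nK(r)$ is odd in $r$, so
\[
F(a)=\sum_{n\ge1}nW_nI_n\sin na,\qquad I_n=\int_\R(1-\cos nK)\,dr=\int_0^{2\pi}\frac{1-\cos nb}{\sqrt{2W(b)}}\,db .
\]
Thus (H2) fails if and only if $I_n$ takes a single value on the set $\{n\ge1:W_n\ne0\}$. By the Riemann--Lebesgue lemma, for every $\theta\in(0,\pi)$,
\[
\liminf_{n\to\infty}I_n\ge\int_\theta^{2\pi-\theta}\frac{db}{\sqrt{2W(b)}} .
\]
The right side diverges as $\theta\to0$, so $I_n\to\infty$. Hence (H2) can fail only if the above set is finite.

For \eqref{dsg} with $\kappa\ne0$ the set is $\{1,2\}$. The substitution $p=\cos(b/2)$ shows that $I_2-I_1$ is a positive multiple of
\[
\int_0^1(4p^2-1)\sqrt{\frac{1+\kappa/4}{1+\kappa p^2}}\,dp .
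\]
For $p\ne1/2$ the integrand is strictly decreasing in $\kappa$. The integral equals $1/3$ at $\kappa=0$ and tends to $-\infty$ as $\kappa\to\infty$. So it has exactly one zero $\kappa_*$, and $\kappa_*>0$. \qed

\begin{thebibliography}{99}
\bibitem{AFS} W. K. Abou Salem, J. Fr\"ohlich, I. M. Sigal, Colliding solitons for the nonlinear Schr\"odinger equation, Comm. Math. Phys. 291 (2009).
\bibitem{ALY1} M. A. Amin, E. A. Lim, I-S. Yang, Clash of kinks: phase shifts in colliding nonintegrable solitons, Phys. Rev. Lett. 111 (2013), 224101.
\bibitem{ALY2} M. A. Amin, E. A. Lim, I-S. Yang, A scattering theory of ultrarelativistic solitons, Phys. Rev. D 88 (2013), 105024.
\bibitem{B} E. B. Bogomol'nyi, The stability of classical solutions, Sov. J. Nucl. Phys. 24 (1976).
\bibitem{CPS} D. K. Campbell, M. Peyrard, P. Sodano, Kink-antikink interactions in the double sine-Gordon equation, Physica D 19 (1986).
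\bibitem{CJ} G. Chen, J. Jendrej, Kink networks for scalar fields in dimension $1+1$, Nonlinear Anal. 215 (2022).
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
\bibitem{CM1} S. Cuccagna, M. Maeda, On weak interaction between a ground state and a non-trapping potential, J. Differential Equations 256 (2014).
\bibitem{CM2} S. Cuccagna, M. Maeda, On weak interaction between a ground state and a trapping potential, Discrete Contin. Dyn. Syst. 35 (2015).
\bibitem{DT} P. Deift, E. Trubowitz, Inverse scattering on the line, Comm. Pure Appl. Math. 32 (1979).
\bibitem{GHLY} J. T. Giblin, L. Hui, E. A. Lim, I-S. Yang, How to run through walls: dynamics of bubble and soliton collisions, Phys. Rev. D 82 (2010), 045019.
\bibitem{HMZ} J. Holmer, J. Marzuola, M. Zworski, Fast soliton scattering by delta impurities, Comm. Math. Phys. 274 (2007).
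\bibitem{JKL} J. Jendrej, M. Kowalczyk, A. Lawrie, Dynamics of strongly interacting kink-antikink pairs for scalar fields on a line, Duke Math. J. 171 (2022).
\bibitem{MM1} Y. Martel, F. Merle, Description of two soliton collision for the quartic gKdV equation, Ann. of Math. 174 (2011).
\bibitem{MM2} Y. Martel, F. Merle, Inelasticity of soliton collisions for the 5D energy critical wave equation, Invent. Math. 214 (2018).
\bibitem{MMT} Y. Martel, F. Merle, T.-P. Tsai, Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations, Duke Math. J. 133 (2006).
\bibitem{Mo} A. Moutinho, On the kink-kink collision problem for the $\phi^6$ model with low speed, arXiv preprint (2022).
\bibitem{Mu} C. Mu\~noz, On the inelastic two-soliton collision for gKdV equations with general nonlinearity, Int. Math. Res. Not. (2010).
\bibitem{P} G. Perelman, Two soliton collision for nonlinear Schr\"odinger equations in dimension 1, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011).
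\end{thebibliography}
\end{document}
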